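\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{On $R$-equivalence for complete intersections of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth complete intersection of degrees $d_1,\dots,d_c$ in $\PP^n$ is $2$-Fano when $\sum d_j^2\le n$. Over the function field of a complex curve, this inequality makes all rational points $R$-equivalent. Over a $C_2$ field it gives a rational point, but the general bound for triviality of $R$-equivalence is cubic in the degrees. We prove that the quadratic bound suffices over $k(B)$ and $k((t))$, with arbitrary bad reduction, when $B$ is a curve and $k$ is pseudo algebraically closed of characteristic zero. The same follows over $p$-adic fields, for $p$ large in terms of $n$ and of the depth of the bad reduction. The main ingredient is a connectedness theorem: over such a field $k$, every degeneration of rationally connected varieties with smooth total space has exactly one $R$-equivalence class.
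\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once a projective variety $X$ over a field $K$ is known to have rational points, one wants to know how these points are related. Following Manin, two of them are \emph{$R$-equivalent} if a chain of rational curves defined over $K$ joins them. We write $X(K)/R=1$ when there is exactly one class.

Suppose first that $K$ is the function field of a complex curve. De Jong and Starr \cite{dJS} studied rational simple connectedness of complete intersections $X_{d_1,\dots,d_c}\subset\PP^n$ in the \emph{$2$-Fano} range
\begin{equation}\label{twofano}
d_1^2+\dots+d_c^2\le n,
\end{equation}
and Pirutka \cite{Pir} proved that rational simple connectedness implies $X(K)/R=1$ and $CH_0(X)=\mathbb Z$. Minoccheri \cite{Min} extended this to most smooth complete intersections in a weighted projective space $\PP(e_0,\dots,e_n)$ with $\sum d_j^2<\sum e_i^2$, and obtained weak approximation for them as well. For weak approximation and for zero cycles, recent work has moved on to arbitrary rationally connected varieties (see \cite{DGX}, \cite{Wu}, \cite{TX}).

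The natural place for rational simple connectedness is one dimension higher. Inequality \eqref{twofano} is the Tsen--Lang condition for a rational point over a $C_2$ field, and it is the Artin--Ax--Kochen condition over $\QQ_p$ for large $p$. Starr and Xu \cite{SX} proved existence of points for more general rationally simply connected varieties over global function fields. For $R$-equivalence, the analogy with simply connected groups leads to the following question (compare \cite[\S 10]{CT}).

\begin{ques}\label{question}
Let $K$ be a $C_2$ field, or a $p$-adic field with $p$ large. Does a smooth complete intersection over $K$ that satisfies \eqref{twofano} have $X(K)/R=1$?
\end{ques}

Applying the Tsen--Lang theorem to chains of two lines gives a positive answer only for $n\ge\sum(2d_j^3+d_j)/3$. Madore \cite{Mad} lowered this to $n\ge11$ for cubic hypersurfaces. Over local fields with large residue field, Koll\'ar and Szab\'o \cite{KS} settled the case of good reduction. We know of no earlier result that combines bad reduction with a quadratic bound in arbitrary degree.

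We say that a field $k$ of characteristic $0$ satisfies the \emph{main hypothesis} if $V(k)/R=1$ for every smooth, projective, rationally connected $k$-variety $V$. Pseudo algebraically closed (PAC) fields do. Our main result is the following.

\begin{thm}\label{mainthm}
Let $k$ be a PAC field of characteristic $0$, or any field satisfying the main hypothesis. Assume one of the following:

1) $K$ is the function field of a curve over $k$, the scheme $X\subset\PP_K(e_0,\dots,e_n)$ is defined by forms of degrees $d_1,\dots,d_c$ with $\sum d_j^2<\sum e_i^2$, and $k$ has an extension of each degree $e_i$;

2) $K=k((t))$, and $X\subset\PP^n_K$ is a smooth complete intersection with $\sum d_j^2\le n$.

\noindent Then $X(K)/R=1$, and $\deg:CH_0(X)\to\mathbb Z$ is bijective.
\end{thm}

Part 1) does not require smoothness. Its condition on extensions is empty in ordinary projective space, and it always holds when $k$ is pseudo-finite. For pseudo-finite $k$ the bound \eqref{twofano} cannot be relaxed, since reduced norms give anisotropic forms of degree $d$ in $d^2$ variables over $k((t))$.

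Now let $K$ be a nonarchimedean local field with uniformizer $\varpi$. We say that a complete intersection has \emph{level at most $M$} if it is defined by integral forms $F_1,\dots,F_c$ with the following property: at every primitive integral vector over $\overline K$, some $F_j$ or some maximal minor of the Jacobian matrix takes a value dividing $\varpi^M$. Every smooth complete intersection has finite level. Level $0$ means smooth reduction, and the level of a hypersurface is at most the valuation of its discriminant.

\begin{cor}\label{maincor}
For all $n$ and $M$ there is a constant $p_0(n,M)$ with the following property. If $K$ is a local field of residue characteristic $p\ge p_0(n,M)$, and $X\subset\PP^n_K$ is a smooth complete intersection of level at most $M$ with $\sum d_j^2\le n$, then $X(K)/R=1$.
\end{cor}

For example, for $p>d$ every smooth diagonal hypersurface of degree $d$ has level at most $d-1$ after rescaling the variables. For $n\ge d^2$, Corollary \ref{maincor} therefore covers all of them as soon as $p$ is large in terms of $n$.

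These results answer Question \ref{question} only in part. We do not prove that $p_0$ is independent of $M$. We also do not treat function fields of complex surfaces, because the main hypothesis for $k=\CC(B)$ is itself a question of Colliot-Th\'el\`ene \cite[\S 10]{CT}.

\medskip

The difficulty is that, when the reduction is bad, two rational points may lie on different components of the space of sections. This space is a very singular degeneration of a Fano variety, and we have to pass from one component to another over the ground field. The following theorem makes this possible.

\begin{thm}\label{degeneration}
Let $k$ satisfy the main hypothesis. Let $f:Y\to Z$ be a surjective morphism of projective $k$-varieties of klt type (for instance, smooth) with rationally connected generic fiber. Then $Y_z(k)/R=1$ for every $z\in Z(k)$.
\end{thm}

The existence of a $k$-point in a degenerate fiber is due to Koll\'ar \cite{Kol07} and to Hogadi and Xu \cite{HX}. Over an algebraically closed field, rational chain connectedness of the fibers is a result of Hacon and McKernan \cite{HM}. Theorem \ref{degeneration} combines the two conclusions. It also gives a form of the Chevalley--Warning theorem for $R$-equivalence, with no restriction on singularities.

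\begin{cor}\label{CW}
Let $Q\subset\PP^N_k$ be defined by forms whose degrees add up to at most $N$. Then $Q(k)/R=1$ if $k$ satisfies the main hypothesis, or if $k$ is finite of characteristic large in terms of $N$.
\end{cor}

The paper is organized as follows.

In section 2 we recall the arithmetic notions and the results from birational geometry that we use.

In section 3 we prove Theorem \ref{degeneration}. As in the work of de Fernex, Koll\'ar and Xu on dual complexes \cite{dFKX}, we follow the degenerate fiber through a minimal model program. Each fiber of each step lies in a single component, and this allows an induction on the dimension.

In section 4 we apply the result to the space of sections of Tsen and Lang, and obtain part 1) of Theorem \ref{mainthm}.

In section 5 we pass from $k(t)$ to $k((t))$. A very free curve survives a small change in the equations, but how small the change must be depends on the curve. We remove this dependence with a quantitative version of the comb constructions of \cite{GHS} and \cite{Kol04}.

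In section 6 we deduce part 2) of Theorem \ref{mainthm} and Corollary \ref{maincor}.

\section{Preliminaries}

Fields have characteristic $0$, except for the finite and local fields in the two corollaries. A variety is an integral, separated scheme of finite type over a field. We call it \emph{rationally connected} if it is geometrically integral and a smooth projective model is rationally connected over the algebraic closure. A point is rationally connected.

\subsection{Arithmetic notions}

For a proper scheme $X$ over a field $K$, $R$-equivalence on $X(K)$ is generated by $u(0)\sim u(\infty)$, where $u:\PP^1_K\to X$ is a morphism. If $X(K')/R=1$ for every finite extension $K'/K$, then $\deg:CH_0(X)\to\mathbb Z$ is bijective. Indeed, fix $x\in X(K)$. A closed point with residue field $K'$ is the image of a $K'$-point that is $R$-equivalent to $x$, so it is rationally equivalent to $[K':K]\,x$.

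\begin{hyp}[Main hypothesis]
Every smooth, projective, rationally connected $k$-variety $V$ has $V(k)/R=1$. In particular, $V(k)\neq\emptyset$.
\end{hyp}

By Weil restriction, the main hypothesis passes to finite extensions of $k$. Recall that $k$ is PAC if every geometrically integral $k$-variety has a $k$-point. A nonprincipal ultraproduct of finite fields of increasing characteristic is PAC of characteristic $0$ \cite{Ax}.

\begin{thm}[\cite{KS}, \cite{Kol99}; see also {\cite[\S 10]{CT}}]\label{kollar}
\

1) A PAC field satisfies the main hypothesis.

2) Let $X$ be smooth, projective and rationally connected over $K=k((t))$. Two distinct $R$-equivalent points of $X(K)$ are the images of $0$ and $\infty$ under a single very free morphism $\PP^1_K\to X$.
\end{thm}

\subsection{Singularities and contractions}

We use the terminology of \cite{Kol13}. A normal variety $Z$ is of \emph{klt type} if $(Z,\Delta)$ is klt for some effective $\QQ$-divisor $\Delta$. A \emph{contraction} is a projective morphism $g:W\to T$ of normal varieties with $g_*\OO_W=\OO_T$.

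The following facts hold over any field of characteristic $0$. For the minimal model program in this generality, see \cite{LM}. The proof of 3) uses only this program and Bertini's theorem.

\begin{thm}\label{mmp}
All varieties below are projective.

1) \textup{\cite{BCHM}} Let $(W,\Gamma)$ be a $\QQ$-factorial klt pair with a morphism to $Z$. If $W\to Z$ is birational, some $(K_W+\Gamma)$-minimal model program over $Z$ ends with a minimal model. If $K_W+\Gamma$ is not pseudoeffective over $Z$, some such program ends with a Mori fiber space.

2) \textup{\cite{Zha}, \cite{Amb}} Let $g:W\to T$ be a contraction, with $(W,\Gamma)$ klt and $-(K_W+\Gamma)$ ample over $T$. Then the generic fiber of $g$ is rationally connected, and $T$ is of klt type.

3) \textup{\cite[Lemma 1]{Xu}} Let $z$ be a closed point of a klt pair $(Z,\Delta)$ of positive dimension. There is a birational contraction $\mu:Z'\to Z$, an isomorphism away from $z$, such that $E=\mu^{-1}(z)$ is a prime $\QQ$-Cartier divisor, $-E$ is $\mu$-ample, and $(Z',E+\mu_*^{-1}\Delta)$ is plt.
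\end{thm}

In 3), the divisor $E$ is normal and geometrically connected over $\kappa(z)$, and it is log Fano by adjunction. Hence it is rationally connected over $\kappa(z)$.

\begin{thm}\label{ghs}
\

1) \textup{\cite{GHS}} A variety that dominates a rationally connected variety with rationally connected generic fiber is rationally connected.

2) \textup{\cite{HX}} Let $W\to C$ be a projective surjection from a variety to a smooth curve, with rationally connected generic fiber. The fiber over any closed point $z$ contains a rationally connected $\kappa(z)$-subvariety.
\end{thm}

\section{Fibers of rationally connected fibrations}

In this section $k$ satisfies the main hypothesis. We first isolate the morphisms that preserve the set of $R$-equivalence classes.

\begin{defin}
A morphism $g:Y\to Z$ of projective $k$-schemes is \emph{good} if:

(a) for every point $z$ of the scheme $Z$, there is a $\kappa(z)$-morphism to $Y_z$ from a smooth, projective, rationally connected $\kappa(z)$-variety; and

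(b) for every $z\in Z(k)$, all $k$-points of $Y_z$ are $R$-equivalent in $Y_z$.
\end{defin}

By the main hypothesis, (a) alone implies that $Y(k)\to Z(k)$ is surjective.

\begin{lem}\label{lift}
If $g$ is good, then $Y(k)/R\to Z(k)/R$ is bijective.
\end{lem}

\begin{proof}
Let $u:\PP^1_k\to Z$ be a morphism. By (b), it is enough to find two $R$-equivalent $k$-points of $Y$ lying over $u(0)$ and $u(\infty)$.

Apply (a) to the image of the generic point of $\PP^1$, extend scalars to $k(\PP^1)$, spread out and resolve. This gives a smooth projective variety $W$, a morphism $W\to\PP^1$ with rationally connected generic fiber, and a morphism $W\to Y$ covering $u$. By Theorem \ref{ghs} 2) and the main hypothesis, the fibers $W_0$ and $W_\infty$ have $k$-points. By Theorem \ref{ghs} 1), $W$ is rationally connected, so these points are $R$-equivalent in $W$. Their images in $Y$ are the points we want.
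\end{proof}

Condition (a) is supplied by the theorem of Hogadi and Xu. We recall how the general case reduces to that of a curve.

\begin{lem}\label{parta}
A morphism $f:Y\to Z$ as in Theorem \ref{degeneration} satisfies (a).
\end{lem}

\begin{proof}
This is clear at the generic point of $Z$. The local ring at any other point $z$ is the local ring at a closed point of a variety over a finitely generated extension of $k$. So the construction of Theorem \ref{mmp} 3), which is local at $z$, applies. It gives $Z'$ and a divisor $E$ that is rationally connected over $\kappa(z)$.

Choose a projective birational model $W$ of $Y$ that maps to both $Y$ and $Z'$. The local ring of $Z'$ at the generic point $\eta$ of $E$ is the local ring of a smooth curve over some field. By Theorem \ref{ghs} 2), $W_\eta$ contains a rationally connected $\kappa(\eta)$-subvariety. Its closure over $E$ is rationally connected over $\kappa(z)$ by Theorem \ref{ghs} 1), and it maps to $Y_z$. Take a resolution of this closure.
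\end{proof}

\begin{proof}[Proof of Theorem \ref{degeneration}]
By Lemma \ref{parta} the fiber has a $k$-point, so we only have to prove (b). We use induction on $m=\dim Y$.

Lemma \ref{parta} also shows that a resolution of $Y$ is surjective on $k$-points. We may therefore replace $Y$ by any resolution. If $Z$ is a point, the statement is then the main hypothesis. This case includes $m=0$.

Assume that $\dim Z>0$. Choose $\Delta$ with $(Z,\Delta)$ klt, and let $\mu:Z'\to Z$ and $E$ be as in Theorem \ref{mmp} 3). Let $W$ be a resolution of $Y$ with a morphism $h:W\to Z'$, such that $F=h^{-1}(E)_{\rm red}$ is a simple normal crossing divisor. Since $F=(W_z)_{\rm red}$, we must show that $F(k)/R=1$.

\smallskip
\emph{Step 1: the program.} If $\dim Y>\dim Z$, set $\Gamma=F$. The generic fiber of $h$ is rationally connected of positive dimension, so $K_W+\Gamma$ is not pseudoeffective over $Z'$.

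If $\dim Y=\dim Z$, then $h$ is birational, and we take it to be a log resolution of $(Z',E+\mu_*^{-1}\Delta)$. Let $\Gamma$ be the sum of $F$, the strict transform of $\Delta$, and the $h$-exceptional divisors outside $F$ with coefficient $1-\epsilon$. Since the pair on $Z'$ is plt, for small $\epsilon>0$ the divisor $K_W+\Gamma$ is $\QQ$-linearly equivalent over $Z'$ to an effective divisor whose support is the union of all $h$-exceptional divisors.

In both cases $(W,\Gamma)$ is dlt and $\lfloor\Gamma\rfloor=F$. Subtracting a small multiple of $h^*E$ makes the pair klt, and does not change the class of $K_W+\Gamma$ over $Z'$. So Theorem \ref{mmp} 1) gives a terminating $(K_W+\Gamma)$-minimal model program over $Z'$,
$$W=W_0\dashrightarrow W_1\dashrightarrow\dots\dashrightarrow W_s.$$
Each pair $(W_i,\Gamma_i)$ is $\QQ$-factorial and dlt, and $F_i=\lfloor\Gamma_i\rfloor$ is the reduced preimage of $E$.

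Let $g:W_i\to T$ be a divisorial contraction, a flipping contraction, a flipped contraction, or the final Mori fibration. It has relative Picard number one, and $T$ is of klt type. Write $F_T$ for the reduced preimage of $E$ in $T$. We claim that $F_i\to F_T$ is good. Condition (a) follows from Lemma \ref{parta} applied to $g$. To check (b), fix $\tau\in F_T(k)$ and put $\Phi=g^{-1}(\tau)_{\rm red}$. This fiber is geometrically connected, and we may assume that it has positive dimension.

\smallskip
\emph{Step 2: $\Phi$ lies in one component of $F_i$.} A component that is negative on the contracted curves contains all of them, and so it contains $\Phi$. Suppose that there is no such component. The pullback of $E$ is a combination of all components of $F_i$ with positive coefficients, and it has degree $0$ on contracted curves. Hence every component has degree $0$ on them. A component then contains each contracted curve that it meets. As $\Phi$ is connected, any component that meets $\Phi$ contains it.

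\smallskip
\emph{Step 3: induction.} Let $D$ be a component of $F_i$ containing $\Phi$. By adjunction, $D$ is normal and of klt type. Let $D\to T_D\to T$ be the Stein factorization. Since $\Phi$ is geometrically connected, it is the reduced fiber of $D\to T_D$ over a $k$-point.

Suppose first that $-(K_{W_i}+\Gamma_i)$ is $g$-ample. Lower slightly the coefficients of the components of $F_i$ other than $D$, and restrict to $D$. We obtain a klt pair on $D$ whose log canonical divisor is anti-ample over $T_D$. By Theorem \ref{mmp} 2), $T_D$ is of klt type and $D\to T_D$ has rationally connected generic fiber.

Suppose instead that $g$ is a flipped contraction. Then $D\to T_D$ is birational, and $T_D$ is the normalization of $g(D)$. The strict transform of $D$ before the flip has the same $T_D$, so $T_D$ is of klt type by the first case.

Since $\dim D=m-1$, the induction hypothesis applies to $D\to T_D$ in both cases, and gives $\Phi(k)/R=1$. This proves the claim. By Lemma \ref{lift}, the sets $F_i(k)/R$ are all in bijection.

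\smallskip
\emph{Step 4: the last model.} If $\dim Y>\dim Z$, there is a Mori fibration $W_s\to T$, and $F_s(k)/R\simeq F_T(k)/R$. The variety $T$ is of klt type and has dimension less than $m$. The morphism $T\to Z$ has rationally connected generic fiber, and its reduced fiber over $z$ is $F_T$. So $F_T(k)/R=1$ by induction.

If $\dim Y=\dim Z$, the negativity lemma shows that all $h$-exceptional divisors have been contracted. Thus $F_s$ is irreducible, of klt type, and birational to $E$. It is rationally connected, so $F_s(k)/R=1$ by the case in which the base is a point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CW}]
Discard the forms that vanish identically. Let $Z$ be the product of projective spaces that parametrizes tuples of nonzero forms of the given degrees, and let $Y\subset Z\times\PP^N$ be the universal zero locus. Then $Y$ is a product of projective bundles over $\PP^N$, so it is smooth. The generic fiber of $Y\to Z$ is a smooth Fano complete intersection or a point, and $Q$ is a fiber. Theorem \ref{degeneration} gives the first assertion.

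Suppose that the second assertion failed for a sequence of finite fields of increasing characteristic. We may assume that the degrees are constant along the sequence. A nonprincipal ultraproduct of the fields satisfies the main hypothesis. A rational point, or a chain of rational curves joining two given points, is described over the ultraproduct by finitely many coefficients. By \L o\'s's theorem it exists over infinitely many of the finite fields, a contradiction.
\end{proof}

\section{The space of sections}

We now apply Corollary \ref{CW} to the system of equations that appears in the proof of the Tsen--Lang theorem. We need no information about its dimension or its components. The argument works in any transcendence degree.

\begin{prop}\label{sections}
Let $k$ satisfy the main hypothesis and have an extension of each degree $e_i$. Let $K/k$ be finitely generated of transcendence degree $m$. If $X\subset\PP_K(e_0,\dots,e_n)$ is defined by forms $F_j$ of degrees $d_j$ with
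$$\sum_j d_j^{m+1}<\sum_i e_i^{m+1},$$
then $X(K)/R=1$.
\end{prop}

\begin{proof}
Choose a projective model $B$ of $K$ and an effective ample Cartier divisor $H$ on it. Put $A_\ell=H^0(B,\OO(\ell H))\subset K$. Then $\dim_kA_\ell\sim\gamma\ell^m$ for some $\gamma>0$, and $K$ is the fraction field of $\bigcup A_\ell$. After clearing denominators, the coefficients of all $F_j$ lie in some $A_h$. Set
$$V_\ell=\bigoplus_i A_{\ell e_i}.$$
By Hilbert's Theorem 90, every $K$-point of $X$ is represented by a nonzero solution in $K^{n+1}$. After rescaling, any two given points are represented in $V_\ell$ for all large $\ell$.

Choose a $k$-basis of each $A_{\ell e_i}$, and give weight $e_i$ to the corresponding coordinates. On $V_\ell$, the condition $F_j=0$ amounts to $\dim A_{\ell d_j+h}$ equations over $k$ of weighted degree $d_j$.

Let $N_i$ be the norm form of an extension of $k$ of degree $e_i$. It is anisotropic. It represents every $b\in k$, because $N_i(y)=by_0^{e_i}$ has a nontrivial zero by Corollary \ref{CW}. Replace each coordinate of weight $e_i$ by a copy of $N_i$ in $e_i$ new variables. This defines a surjective polynomial map
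$$\nu:k^{N+1}\to V_\ell,\qquad \nu^{-1}(0)=\{0\},\qquad N+1=\sum_ie_i\dim A_{\ell e_i}\sim\gamma\ell^m\sum_ie_i^{m+1}.$$
The pulled back equations are homogeneous, and define a subscheme $Q\subset\PP^N_k$. Their degrees add up to
$$\sum_jd_j\dim A_{\ell d_j+h}\sim\gamma\ell^m\sum_jd_j^{m+1}.$$
For large $\ell$ this sum is at most $N$, so $Q(k)/R=1$ by Corollary \ref{CW}.

The map $\nu$ induces a map $Q(k)\to X(K)$. In particular $X(K)\ne\emptyset$, and the image contains the two given points. It remains to see that this map respects $R$-equivalence. Write a morphism $\PP^1_k\to Q$ as a tuple of binary forms with no common zero, and apply $\nu$. The result is a solution of $F_1=\dots=F_c=0$ in binary forms over $K$, which is nonzero at $0$ and at $\infty$. It defines a morphism $\PP^1_K\to X$ with the required values at these two points.
\end{proof}

Part 1) of Theorem \ref{mainthm} is the case $m=1$. The statement about $CH_0$ follows, because the proposition also applies to every finite extension of $K$.

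\section{The space of combs}

In this section $k$ is any field of characteristic $0$. We put $O=k[[t]]$ and $K=k((t))$, and we write $\overline O$ for the valuation ring of $\overline K$. Let $F=(F_1,\dots,F_c)$ be forms over $O$ that define a smooth Fano complete intersection $X\subset\PP^n_K$ containing the points
$$x=[1:0:\dots:0],\qquad y=[0:1:0:\dots:0].$$
Our goal is the following statement. Its point is that $a$ does not depend on the curves that join $x$ to $y$.

\begin{prop}\label{stability}
There is an integer $a$, depending only on $F$, with the following property. Let $F'\equiv F\pmod{t^a}$ define a complete intersection $X'$ that contains $x$ and $y$. If $x$ and $y$ are $R$-equivalent on $X'$, then they are $R$-equivalent on $X$.
\end{prop}

We will use Hensel's lemma in an equivariant form.

\begin{lem}\label{hensel}
Let $L/K$ be a finite Galois extension with group $G$ and valuation ring $O_L$. Let $M$ and $N$ be finite free $O_L$-modules with semilinear $G$-actions. Let $\Psi:tM\to N$ be an equivariant map given by power series on $M$ with coefficients in $O_L$. If $\Psi(0)\in t^{2b+1}N$ and $t^bN\subset d\Psi_0(M)$, then $\Psi$ has a $G$-fixed zero in $t^{b+1}M$.
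\end{lem}

\begin{proof}
Choose a linear map $S:N\to M$ with $d\Psi_0\circ S=t^b$, and average it over $G$. The series $t^{-2b}\Psi(t^bSv)$ has integral coefficients, constant term in $tN$, and linear term $v$. It therefore has a unique zero in $tN$, and uniqueness shows that this zero is fixed by $G$.
\end{proof}

Without the group action, the same proof gives the usual form of the lemma.

Below, the constants $a_1,a_2,\dots$ depend only on $F$. Since $X$ is smooth, the ideal generated by the $F_j$ and the maximal minors of their Jacobian matrix contains $t^{a_1}x_i^r$ for all $i$, for suitable $a_1$ and $r$. From now on, assume that $F'\equiv F\pmod{t^{a_1+1}}$, and let $J$ be the Jacobian matrix of $F'$. The corresponding ideal for $F'$ contains elements of the form $t^{a_1}(x_i^r+th_i)$. In particular, $X'$ is smooth.

Suppose that $\varphi$ is a base point free $(n+1)$-tuple of sections of a line bundle $\LL$ on a proper $O$-scheme, with $F'(\varphi)=0$. The maximal minors of a matrix annihilate its cokernel, so
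\begin{equation}\label{jac}
t^{a_1}\ \text{ annihilates the cokernel of }\ J(\varphi):\LL^{\oplus(n+1)}\to\bigoplus_j\LL^{d_j}.
\end{equation}

We next construct rational curves on $X'$ with uniformly bounded obstructions. A \emph{tangent datum} is a pair $\xi,\eta\in\overline O^{\,n+1}$ such that $\xi$ is primitive, $F'(\xi)=0$ and $J(\xi)\eta=0$. Write $P_\delta\subset\overline O[w]$ for the module of polynomials of degree at most $\delta$ that are divisible by $w^2$.

\begin{lem}\label{teeth}
There are constants $a_2,a_3$ such that every tangent datum has a \emph{tooth}, that is, an integer $\delta\geq1$ and a vector $\psi\in\overline O[w]^{n+1}$ of degree at most $\delta$ satisfying:

1) $F'(\psi)=0$ and $\psi\equiv\xi+t^{a_2}\eta w\pmod{w^2}$; and

2) $t^{a_3}$ annihilates the cokernel of $J(\psi):P_\delta^{\oplus(n+1)}\to\bigoplus_jP_{\delta d_j}$.

\noindent Put $a_4=2a_3+1$. If a datum and its tooth are defined over a finite extension $L/K$, then every datum over $L$ that is congruent to it modulo $t^{a_4}$ has a tooth over $L$.
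\end{lem}

\begin{proof}
Let $T$ be the $K$-scheme of triples $(F'',\xi,\eta)$, where $F''$ defines a smooth complete intersection $X''$ of degrees $d_1,\dots,d_c$, the vector $\xi$ is a nonzero point of its cone, and $\eta$ is tangent to the cone at $\xi$. Let $U_\delta\to T$ parametrize polynomial solutions $\psi\equiv\xi+\eta w\pmod{w^2}$ of degree at most $\delta$ for which the linear map in 2) is surjective. By the Jacobian criterion, $U=\coprod_\delta U_\delta$ is smooth over $T$.

We check that $U\to T$ is surjective. Over an algebraically closed field, $X''$ is rationally connected, so there is a very free curve $g:\PP^1\to X''$ with any prescribed tangent vector at $0$ \cite[IV.3]{Kol96}. Write $g$ as a vector $\psi$ of polynomials of degree at most $\delta=\deg g$, with $\psi(0)=\xi$. Then $\psi'(0)-\eta$ is a multiple of $\xi$. We can make it zero by passing to $(1+bw)^\delta\psi(w/(1+bw))$ for a suitable $b$.

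The kernel of $J(\psi):\OO(\delta)^{\oplus(n+1)}\to\bigoplus\OO(\delta d_j)$ is an extension of $g^*T_{X''}$ by $\OO$. It is not split, because its class pulls back along $T_{\PP^1}\to g^*T_{X''}$ to $c_1(\OO(\delta))\ne0$. Hence the kernel is ample, and its twist by $\OO(-2)$ has no $H^1$. This says that $\psi\in U_\delta$.

We now claim that, for some $b$, every triple $(F',\xi,\eta)$ as in the lemma has a lift to $U$ with the following bounds: $\delta\le b$, the coefficients lie in $t^{-b}\overline O$, and some maximal minor of the map in 2) has valuation at most $b$. If not, choose a counterexample for each $b$ and take an ultraproduct. We get a triple over an ultrapower $O^*$ of $\overline O$. By the choice of $a_1$, it is a point of $T$ with values in $O^*[1/t]$. This is a valuation ring with algebraically closed fraction field, so it is strictly henselian, and the point lifts to $U$. The lift satisfies the three bounds for some finite $b$, which contradicts \L o\'s's theorem.

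Replacing $w$ by $t^bw$ makes $\psi$ integral, and changes the valuation of the minor by a bounded amount. This gives 1) and 2), with $a_2=b$.

For the last assertion, replace the first two coefficients of $\psi$ by those of the new datum, and correct the remaining ones by Hensel's lemma. The new $\psi$ is congruent to the old one modulo $t^{a_3+1}$, so 2) still holds by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
By Theorem \ref{kollar} 2), there is a morphism $f:\PP^1_K\to X'$ with $f(0)=x$ and $f(\infty)=y$. We attach teeth to it until its obstructions are annihilated by a bounded power of $t$.

\smallskip
\emph{Step 1: the handle.} Apply stable reduction to the $2$-pointed map $f$. Over a finite Galois extension $L/K$ with group $G$, we get a $G$-equivariant semistable model $\sC$ of $\PP^1_L$ on which $f$ extends to a morphism to $\PP^n$. The points $0$ and $\infty$ extend to disjoint sections in the smooth locus; let $\Sigma$ be their sum. We will enlarge $L$ when necessary, and replace $\sC$ by its base change.

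Let $\LL=f^*\OO(1)$, let $\varphi$ be the tuple of sections that defines $f$, and let $\KK=\ker J(\varphi)$. The sheaf $\KK$ is reflexive, so it is locally free on the smooth locus of $\sC$. Write $\KK_0$ for its restriction to the geometric special fiber.

The dual of $H^1(\KK_0(-\Sigma))$ is $\operatorname{Hom}(\KK_0(-\Sigma),\omega)$, where $\omega$ is the dualizing sheaf. A nonzero element of this space is nonzero at a general point of some component. We can therefore choose smooth points $q_1,\dots,q_s$ of the special fiber, outside $\Sigma$ and in distinct Galois orbits, and local sections $\eta_b$ of $\KK$ that are nonzero at $q_b$, such that no nonzero element kills all the vectors $\eta_b(q_b)$.

Let $p_b$ be any section of $\sC$ through $q_b$. Let $\KK^+\supset\KK$ be the sheaf of sections that may have a simple pole along each $p_b$ in the direction $\eta_b$. By the choice just made, $\KK^+(-\Sigma)$ has no $H^1$ on the special fiber. Hence
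\begin{equation}\label{van}
H^1(\sC,\KK^+(-\Sigma))=0.
\end{equation}

\smallskip
\emph{Step 2: the teeth.} We need the conjugates of $p_b$ to be distinct and not too close to each other. By averaging, choose a formal fiber coordinate $\zeta_b$ at $q_b$ that the stabilizer $G_b$ of $q_b$ multiplies by units of $O_L$. Trivialize $\LL$ near $q_b$. The values of $\varphi$ and $\eta_b$ along $\zeta_b=0$ form a tangent datum. Enlarge $L$ so that these $s$ data have teeth over $L$, and let $\varpi$ be a uniformizer of $L$.

An element $\sigma\in G_b$ sends the section $\zeta_b=t^{a_4}\theta$ to the section $\zeta_b=t^{a_4}\chi_\sigma\sigma(\theta)$, for some unit $\chi_\sigma$. If $\sigma\ne1$, the $k$-linear map $\theta\mapsto\chi_\sigma\sigma(\theta)-\theta$ on $O_L/\varpi^2$ is nonzero. Otherwise $\chi_\sigma\equiv1$ and $\sigma$ would act trivially on $O_L/\varpi^2$, which is impossible in residue characteristic $0$. Since $k$ is infinite, some $\theta_b\in O_L$ lies in none of the kernels.

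Let $p_b$ be the section $\zeta_b=t^{a_4}\theta_b$. By Lemma \ref{teeth}, the datum $(\varphi(p_b),\eta_b(p_b))$ has a tooth $\psi_b$ over $L$. The group $G$ acts freely on the set $\{p_\alpha\}$ of all conjugates of $p_1,\dots,p_s$. Conjugation therefore assigns a tooth $\psi_\alpha$, with degree bound $\delta_\alpha$, to each $p_\alpha$.

Blow up the points where two of the $p_\alpha$ meet, and repeat until they are disjoint. We get an equivariant semistable model $\sC'\to\sC$. Two distinct conjugates through $q_b$ have $\zeta_b$-coordinates whose difference divides $t^{a_4+1}$. This has two consequences:

\begin{itemize}
\item a fiber coordinate along $p_b$ on $\sC'$ is $z_b=(\zeta_b-\zeta_b(p_b))/\lambda_b$, where $\lambda_b$ divides $t^{a_4+1}$;
\item over $q_b$, the function $t^{a_4+1}/(\zeta_b-\zeta_b(p_b))$ is regular on $\sC'$ except for its simple pole along $p_b$.
\end{itemize}

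\noindent Define the other coordinates $z_\alpha$ by conjugation.

\smallskip
\emph{Step 3: smoothing the comb.} Let $S=\Spec O_L[[\epsilon_\alpha]]$, with one variable for each $\alpha$, and let $G$ permute the variables. Let $\pi:\sD\to S$ be the blow-up of $\sC'\times S$ along the disjoint loci $p_\alpha\times\{\epsilon_\alpha=0\}$. This is a flat family of nodal curves of genus $0$. Its restriction to $\epsilon=0$ is the handle $\sC'$ with a projective line attached along each $p_\alpha$. The coordinate on this line is $w_\alpha=\epsilon_\alpha/z_\alpha$.

The strict transform $\tilde p_\alpha$ of $p_\alpha\times S$ meets the line at $w_\alpha=\infty$. Put $\mathscr M=\LL(\sum\delta_\alpha\tilde p_\alpha)$, and
$$\mathscr V=\pi_*\mathscr M(-\Sigma)^{\oplus(n+1)},\qquad \mathscr W=\bigoplus_j\pi_*\mathscr M^{d_j}(-\Sigma).$$
Over $\epsilon=0$, the tuple $\varphi$ and the teeth $\psi_\alpha$ glue to a tuple of sections of $\mathscr M$. These sections separate the two marked points on the closed fiber, because $x$ and $y$ have distinct reductions. Moreover, $\mathscr M$ has nonnegative degree on every component. So $\mathscr M^d(-\Sigma)$ has no $H^1$ on the closed fiber for $d\ge1$. It follows that $\mathscr V$ and $\mathscr W$ are free and commute with base change. It also follows that the glued tuple extends to a tuple $\varphi_\epsilon$ on $\sD$ with unchanged values along $\Sigma$.

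By averaging, we take $\varphi_\epsilon$ to be invariant, and we identify $\mathscr V$ and $\mathscr W$ equivariantly with the constant modules on their restrictions $\mathscr V_0$ and $\mathscr W_0$ to $\epsilon=0$. Since $F$ and $F'$ vanish at $x$ and $y$, we obtain two equivariant power series
$$\Psi(\epsilon,u)=F(\varphi_\epsilon+u),\qquad\Psi'(\epsilon,u)=F'(\varphi_\epsilon+u),\qquad u\in\mathscr V_0,$$
with values in $\mathscr W_0$. By construction, $\Psi'(0)=0$.

\smallskip
\emph{Step 4: the derivative.} Consider a tangent vector at the origin, with $\epsilon$-components $e_\alpha\in O_L$. On the handle, the corresponding derivative of $\varphi_\epsilon+u$ is a rational section $\dot\varphi$ of $\LL(-\Sigma)^{\oplus(n+1)}$. The equation $z_\alpha w_\alpha=\epsilon_\alpha$ shows that its only poles are along the $p_\alpha$, with polar parts
\begin{equation}\label{polar}
e_\alpha\,\psi_\alpha'(0)/z_\alpha.
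\end{equation}
Every rational section with these polar parts occurs, since every regular section on the handle extends to the comb. On the handle, the derivative of $\Psi'$ is $J(\varphi)\dot\varphi$.

Let $g\in\mathscr W_0$. Its restriction to $\sC'$ comes from $\sC$. By \eqref{jac} and \eqref{van}, there is a rational section $v$ on $\sC$, vanishing along $\Sigma$, such that $J(\varphi)v=t^{a_1}g$ on the handle. Its only polar parts are
$$\rho_b\,\eta_b(p_b)/(\zeta_b-\zeta_b(p_b)),\qquad\rho_b\in O_L,\quad b=1,\dots,s.$$
Recall that $\psi_b'(0)=t^{a_2}\eta_b(p_b)$. By the two consequences noted in Step 2, the section $t^{a_2+a_4+1}v$ on $\sC'$ is of the form \eqref{polar}, with $e_b=\rho_bt^{a_4+1}/\lambda_b$ and with all other $e_\alpha$ equal to $0$.

Thus, modulo the image of $d\Psi'_0$, the section $t^{a_1+a_2+a_4+1}g$ vanishes on the handle. On each attached line it is then a tuple of polynomials divisible by $w_\alpha$. After multiplying by $t^{a_1}$, we can remove the linear terms using \eqref{jac}. After multiplying further by $t^{a_3}$, we can remove the rest using Lemma \ref{teeth} 2). Therefore the cokernel of $d\Psi'_0$ is annihilated by $t^{a_5}$, where
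$$a_5=2a_1+a_2+a_3+a_4+1.$$

Take $a=2a_5+1$. Then $\Psi\equiv\Psi'\pmod{t^a}$. So $\Psi(0)\in t^{2a_5+1}\mathscr W_0$, and $t^{a_5}$ annihilates the cokernel of $d\Psi_0$ by Nakayama's lemma. Lemma \ref{hensel} gives a $G$-fixed zero $(\epsilon,u)$ of $\Psi$.

Restrict $\varphi_\epsilon+u$ to $\PP^1_L\setminus\{p_\alpha\}$. We obtain $G$-invariant rational sections of $f^*\OO(1)$ that satisfy $F=0$ and agree with $\varphi$ at $0$ and $\infty$. They define a morphism $\PP^1_K\to X$ that joins $x$ to $y$.
\end{proof}

\section{Laurent series and local fields}

We can now complete the proofs of the results in the introduction.

\begin{proof}[Proof of Theorem \ref{mainthm}, part 2)]
Inequality \eqref{twofano} implies that $X$ is Fano or a point. Choose equations $F$ over $k[[t]]$, and let $F'$ be their truncation modulo a high power of $t$. By Proposition \ref{sections}, $F'$ has a primitive zero over $k[t]$. Then \eqref{jac} and Hensel's lemma give a point of $X(K)$.

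Let $x,y\in X(K)$ be distinct. Change coordinates so that they are the first two coordinate points, and choose $F$ and $F'$ again, truncating modulo the power $t^a$ of Proposition \ref{stability}. The variety $X'$ is defined over $k(t)$, and it still contains $x$ and $y$. These points are $R$-equivalent on $X'$ by Proposition \ref{sections}, and hence on $X$ by Proposition \ref{stability}.

Every finite extension of $K$ has the form $k'((t'))$, with $k'/k$ finite. Since $k'$ satisfies the main hypothesis, the statement about $CH_0$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Suppose that there are counterexamples $X_\nu$ over local fields $K_\nu$ whose residue characteristics tend to infinity. We may assume that they all have the same degrees. Choose equations that show that the level is at most $M$. Let $O^*$ be a nonprincipal ultraproduct of the valuation rings, let $\varpi\in O^*$ be given by the uniformizers, and let $\mathscr X\subset\PP^n_{O^*}$ be given by the equations.

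The residue field $k$ of $O^*$ is PAC of characteristic $0$. By countable saturation, $O^*/\bigcap_m\varpi^mO^*$ is a complete discrete valuation ring, so it is isomorphic to $k[[t]]$. Therefore $\Lambda=O^*[1/\varpi]$ is a henselian valuation ring with residue field $K=k((t))$. The bound on the level passes to the ultraproduct, and $\varpi^M$ is a unit in $\Lambda$. It follows that $\mathscr X_\Lambda$ is smooth over $\Lambda$.

By Theorem \ref{mainthm}, $\mathscr X(K)/R=1$. A $K$-point lifts to $\Lambda$, so $X_\nu(K_\nu)\ne\emptyset$ for almost all $\nu$. For these $\nu$, choose two points that are not $R$-equivalent. They give points $x,y\in\mathscr X(\Lambda)$, and the fibers have positive dimension.

Choose a third point $z\in\mathscr X(\Lambda)$ whose reduction differs from those of $x$ and $y$. By Theorem \ref{kollar} 2), a very free curve over $K$ joins the reductions of $x$ and $z$. The scheme of morphisms $\PP^1\to\mathscr X_\Lambda$ with $0\mapsto x$ and $\infty\mapsto z$ is smooth over $\Lambda$ at this curve, so the curve lifts. The same applies to $y$ and $z$. By \L o\'s's theorem, the two chosen points of $X_\nu$ are $R$-equivalent for almost all $\nu$, a contradiction.
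\end{proof}

\end{document}
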